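\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\sav}[2]{\langle #1\rangle^{\sigma}_{#2}}
\newcommand{\E}{\mathbb E}
\newcommand{\MR}{\mathcal M_{\mathcal R}}

\begin{document}

\title{The optimal weighted exponent for the strong maximal function in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension three the optimal power of the $A_p$ constant in the weighted bound for the strong maximal function is Buckley's exponent $1/(p-1)$, for every $1<p<\infty$. In all dimensions we obtain the exponent $1/(p-1)+1/p$, which does not grow with the dimension. Both bounds hold up to a logarithmic factor. The proofs combine a randomized covering of level sets with an embedding theorem for sparse families of rectangles.
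\end{abstract}

\maketitle

\section{Introduction}

Write $\mathcal R$ for the family of axis-parallel rectangles in $\mathbb R^d$ and $\av fR$ for the average of $f$ on $R$. The strong maximal function is
\[
\MR f=\sup_{R\in\mathcal R}\av{|f|}R\ind_R .
\]
For $1<p<\infty$, it is bounded on $L^p(w)$ exactly when
\[
[w]_{A_p(\mathcal R)}=\sup_{R\in\mathcal R}\av wR\av\sigma R^{p-1}<\infty,
\qquad \sigma=w^{1-p'}.
\]
When $d=1$, Buckley \cite{B} proved that its norm is at most a constant times $[w]_{A_p}^{1/(p-1)}$, and that no smaller power works. Using this in one variable after another gives
\begin{equation}\label{iteration}
\|\MR f\|_{L^p(w)}\lesssim_{p,d}[w]_{A_p(\mathcal R)}^{\frac d{p-1}}\|f\|_{L^p(w)} .
\end{equation}
Weights of one variable show that the optimal exponent is at least $\frac1{p-1}$ in every dimension. Luque, P\'erez and Rela \cite[Section 5]{LPR} asked whether Buckley's bound holds for rectangles.

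There has been recent progress from both sides. Lerner \cite{L} constructed planar weights for which the $L^2(w)$ norm is at least $c[w]_{A_2(\mathcal R)}\sqrt{\log[w]_{A_2(\mathcal R)}}$, so Buckley's bound can hold only with a correction. Ombrosi and Rey \cite{OR} lowered the exponent in \eqref{iteration} to
\begin{equation}\label{ORexp}
\frac d{p-1}-\frac{\lfloor d/2\rfloor}{2p(p-1)} .
\end{equation}
Our main result identifies the optimal exponent in up to three dimensions, for the whole range of $p$.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $d\le3$. There is $C=C(p)$ such that, for every $w\in A_p(\mathcal R)$,
\[
\|\MR f\|_{L^p(w)}\lesssim_p[w]_{A_p(\mathcal R)}^{\frac1{p-1}}
\log^C\big(e[w]_{A_p(\mathcal R)}\big)\|f\|_{L^p(w)} .
\]
\end{theorem}

For example, in $\mathbb R^3$ the exponent on $L^4(w)$ drops from $23/24$ to $1/3$. By Lerner's example, the logarithm cannot be omitted when $p=2$ and $d=2,3$.

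One cannot simply dominate $\MR$ by a sparse operator, as is done for cubes \cite{BCOR}. Passing to a sparse subfamily as in \cite{CF} costs a power of the $A_p$ constant. We instead cover a level set by rectangles chosen at random, in proportion to the oscillation of the function in each direction. Since the average of the function stays large on these rectangles, the $A_p$ condition is used on them only once.

It remains to add up the oscillations. We show that they behave like a sparse family, up to errors controlled by slices of lower dimension. For sparse families we prove an embedding theorem that is linear in the characteristic of $\sigma$, up to logarithms. It rests on the intersections of pairs of rectangles, an idea used for planar antichains in \cite{OR}. The sorting of pairs according to a splitting of the coordinates also appears in \cite{PP}.

The covering and the embedding work in any dimension, and give our second result.

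\begin{theorem}\label{alld}
Let $1<p<\infty$ and $d\ge2$. There is $C=C(p,d)$ such that, for every $w\in A_p(\mathcal R)$,
\[
\|\MR f\|_{L^p(w)}\lesssim_{p,d}[w]_{A_p(\mathcal R)}^{\frac1{p-1}+\frac1p}
\log^C\big(e[w]_{A_p(\mathcal R)}\big)\|f\|_{L^p(w)} .
\]
\end{theorem}

Thus the optimal exponent is always less than twice Buckley's. The exponent in Theorem \ref{alld} is smaller, in every dimension, than the value of \eqref{ORexp} in the plane. We do not close the remaining gap of $1/p$ for $d\ge4$, and we do not determine the best power of the logarithm.

Theorem \ref{alld} is proved at the end of Section \ref{sec2}, and Theorem \ref{main} at the end of Section \ref{sec3}.

\section{Sparse families, coverings, and the bound in every dimension}\label{sec2}

From now on, constants depend only on $d$, $p$ and the auxiliary exponents $q,\kappa$, unless stated otherwise. The constant $C$ may change from line to line.

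By the one-third trick (see \cite{LPW}), monotone convergence and scaling, it suffices to consider dyadic rectangles in $[0,1)^d$ with sides at least $2^{-n}$. Let $M$ be their maximal function. We write the test function as $f\sigma$ with $f\ge0$, and compare $\int M(f\sigma)^pw$ with $\int f^p\sigma$. Averaging $w$, $\sigma$ and $f\sigma$ over the cubes of side $2^{-n}$ preserves the first integral and does not increase the second. After this averaging, with $A=[w]_{A_p(\mathcal R)}$, we have
\begin{equation}\label{standing}
w\sigma^{p-1}\ge1,\qquad \av wR\av\sigma R^{p-1}\le A\quad\text{for all dyadic }R .
\end{equation}
These are the only relations between $w$ and $\sigma$ that we use. Set
\[
Q=A^{1/(p-1)},\qquad L=\log(eA),\qquad \sav fR=\frac1{\sigma(R)}\int_Rf\sigma .
\]
By \eqref{standing}, the dyadic characteristics satisfy $[w]_{A_p}\le A$ and $[\sigma]_{A_{p'}}\le Q$.

We need a slightly more flexible setting. Fix a partition of $[0,1)$, up to a null set, into dyadic intervals called \emph{leaves}. A \emph{rectangle} will be a dyadic rectangle each of whose sides contains a leaf, and $M$ is the corresponding maximal function. The weights $w,\sigma$ satisfy \eqref{standing} and are bounded above and below. They, and the functions to be estimated, are constant on products of leaves. For $\alpha\subseteq\{1,\dots,d\}$, we write $R_\alpha$ for the product of the sides $R_j$, $j\in\alpha$.

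A \emph{sparse system} is a finite family of functions $e_R\ge0$, supported in the rectangles $R$, with $\sum_Re_R\le1$. Put $a_R=\av{e_R}R$. Its \emph{height} at a rectangle $P$, or at a point $x$, is
\[
D(P)=\sum_{R\supseteq P}a_R,\qquad D(x)=\sum_Ra_R\ind_R(x).
\]
A \emph{height function on $S$} is a bounded multiple of the height of a sparse system of subrectangles of $S$. This class is closed under averages, under sums of boundedly many terms, and under tensor products. Write $\ell(t)=\log(e+t)$.

\begin{lemma}\label{height}
Let $(e_R)$ be a sparse system. For each $R$ with $a_R>0$ there is a height function $D_R$ on $R$, with $D_R(R)\ge1$, such that for every rectangle $P$ and every $t\ge1$,
\[
\sum_{R\supseteq P:\ D_R(P)\le t}a_R\lesssim t\,\ell(t)^C .
\]
\end{lemma}

\begin{proof}
We use induction on $d$, and may assume that the $e_R$ are dyadic step functions. Split the coordinates into nonempty sets $\alpha$ and $\gamma$. For fixed $x_\alpha$, the functions $e_R(x_\alpha,\cdot)$ form a sparse system in the variables $\gamma$, once we add those with the same $R_\gamma$. Let $a_R(x_\alpha)$ be the average of $e_R(x_\alpha,\cdot)$ on $R_\gamma$, and let $D_{R_\gamma,x_\alpha}$ be given by the induction hypothesis. Then
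\[
D_R^\gamma=\frac1{a_R|R_\alpha|}\int_{R_\alpha}a_R(x_\alpha)D_{R_\gamma,x_\alpha}\,dx_\alpha
\]
is a height function on $R_\gamma$.

Fix $S_\gamma$ and $v\ge1$. For each $R$ with $R_\gamma\supseteq S_\gamma$ and $D_R^\gamma(S_\gamma)\le v$, put
\[
\tilde e_R(x_\alpha)=a_R(x_\alpha)\ind\{D_{R_\gamma,x_\alpha}(S_\gamma)\le2v\}.
\]
Chebyshev's inequality gives $\av{\tilde e_R}{R_\alpha}\ge a_R/2$. The induction hypothesis gives $\sum_R\tilde e_R\lesssim v\ell(v)^{C_0}$ for some $C_0$. Let $\theta(v)=v^{-1}\ell(v)^{-C_0-2}$. Summing over dyadic $v$, we see that
\[
G_S^\alpha=\sum_{R:\ R_\alpha\subseteq S_\alpha,\ R_\gamma\supseteq S_\gamma}
a_R\,\theta\big(D_R^\gamma(S_\gamma)\big)\ind_{R_\alpha}
\]
is a height function on $S_\alpha$. Define
\[
D_S=\ind_S+\sum_{R\subseteq S}a_R\ind_R
+\sum_{(\alpha,\gamma)}\big(\ind_{S_\alpha}+G_S^\alpha\big)\otimes D_S^\gamma .
\]
The last sum is empty when $d=1$.

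Consider the rectangles $S\supseteq P$ with $D_S(P)\le t$. All the numbers $D_S^\gamma(P_\gamma)$ lie in $[1,t]$. Sort the rectangles into $O(\ell(t)^C)$ classes, on each of which every one of these numbers is constant up to a factor $2$. Fix a class, and let $N$ be the sum of its coefficients $a_S$.

Take $R,S$ in the class with $R_1\subseteq S_1$, and let $\alpha=\{j:R_j\subseteq S_j\}$. If $\alpha$ contains every coordinate, then $R$ contributes $a_R$ to $D_S(P)$. Otherwise, since $D_R^\gamma(S_\gamma)\le D_R^\gamma(P_\gamma)$, it contributes at least
\[
a_R\,\theta\big(D_R^\gamma(P_\gamma)\big)D_S^\gamma(P_\gamma)\gtrsim a_R\ell(t)^{-C}.
\]
Every pair satisfies $R_1\subseteq S_1$ in one of its two orders. Hence
\[
N^2\ell(t)^{-C}\lesssim\sum_Sa_SD_S(P)\le tN ,
\]
and summing over the classes finishes the proof.
\end{proof}

\begin{theorem}\label{embedding}
For $1<q<\infty$, every sparse system and every $f\ge0$,
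\[
\sum_Ra_R\,\sigma(R)\big(\sav fR\big)^q\lesssim QL^C\int f^q\sigma .
\]
\end{theorem}

\begin{proof}
Let $\mathcal N\ge1$ be the best constant valid for all sparse systems. It is finite because $\sigma$ is bounded above and below. We have
\[
\av\sigma R\le Q\exp\av{\log\sigma}R\le Q\av{\sigma^{1/2}}R^2 .
\]
So the unweighted $L^2$ bound for $M$ gives $\sum a_R\sigma(R)\lesssim Q\sigma(S)$ for any sparse system of subrectangles of $S$. By H\"older's inequality, every height function $D$ on $S$ satisfies
\[
\int Dg\,\sigma\lesssim\big(Q\sigma(S)\big)^{1/q'}\mathcal N^{1/q}\|g\|_{L^q(\sigma)},\qquad g\ge0 .
\]
In other words, $\sav{D^{q'}}S\lesssim t_0^{q'}$, where $t_0=Q^{1/q'}\mathcal N^{1/q}$. With $D_R$ as in Lemma \ref{height}, a second application of H\"older's inequality gives
\[
\big(\sav fR\big)^q\lesssim\sav{f^q(1+D_R/t_0)^{-q}}R .
\]
Since $q>1$, Lemma \ref{height} shows that
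\[
\sum_Ra_R\ind_R(1+D_R/t_0)^{-q}\lesssim t_0\ell(t_0)^C .
\]
Thus $\mathcal N\lesssim t_0\ell(t_0)^C$, which implies $\mathcal N\lesssim QL^C$.
\end{proof}

We turn to the covering. Call a direction $j$ \emph{active} for $P$ if $P_j$ is not a leaf. Let $r_I$ equal $1$ on the left half of $I$ and $-1$ on the right half. For a set $\alpha$ of active directions, put
\[
\Delta_\alpha g(P)=\Big\langle g\prod_{j\in\alpha}r_{P_j}\Big\rangle_P,
\qquad
\Gamma_g(P)=\sum_\Pi\prod_{\alpha\in\Pi}\Big(\frac{\Delta_\alpha g(P)}{\av gP}\Big)^2 .
\]
Here $\Pi$ runs over the partitions of the set of active directions. Thus $\Delta_\emptyset g(P)=\av gP$, and $\Gamma_g(P)=1$ if no direction is active.

\begin{theorem}\label{covering}
Let $g\ge0$ be bounded and let $E\subseteq\{Mg>\lambda\}$. Let $\mathcal G$ consist of the rectangles $P$ that meet $E$ and have $\av gP\ge\lambda/2$. Suppose that the numbers $\varrho(P)\ge\av wP$, $P\in\mathcal G$, satisfy, for some $T\ge1$,
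\[
\varrho(P)\le T\varrho(S)\quad\text{whenever }P\subseteq S\text{ and }\av gP\ge\tfrac12\av gS .
\]
Then
\[
w(E)\lesssim\log^d(eT)\,\Sigma,\qquad
\Sigma=\sum_{P\in\mathcal G}\varrho(P)|P|\,\Gamma_g(P).
\]
\end{theorem}

\begin{proof}
Fix $S$ with $\av gS>0$, and fix $0<\eta\le\frac12$. Put $\eta'=\eta/(4d)$ and let $0<\varepsilon\le\eta'^2$. Given $x\in S$, we choose a random rectangle containing $x$ by shrinking the sides of $S$ in order.

At the start of stage $j$ we have a rectangle $P$ with $P_i=S_i$ for $i\ge j$. We also have a partition $\Pi$ of its active directions $i<j$, with $\Delta_\alpha g(P)\ne0$ for $\alpha\in\Pi$. Let $P^l$ be obtained by moving the $j$th side $l$ generations towards $x_j$. For $\alpha\in\Pi\cup\{\emptyset\}$, put
\[
X_l^\alpha=\frac{\Delta_\alpha g(P^l)}{\Delta_\alpha g(P)},\qquad
\xi_l^\alpha=\frac{\Delta_{\alpha\cup\{j\}}g(P^l)}{\Delta_\alpha g(P)} .
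\]
Then $X^\alpha$ is a martingale in $x_j$ that starts at $1$ and has increments $\pm\xi_l^\alpha$. Draw $u$ uniformly from $[0,\varepsilon]$, and for $l=0,1,\dots$ proceed as follows.
\begin{enumerate}
\item If $|X_l^\alpha-1|>\eta'$ for some $\alpha$, the whole procedure \emph{fails}, with output $P^l$.
\item Otherwise, if the $j$th side of $P^l$ is a leaf, end the stage with $P^l$ and $\Pi$.
\item Otherwise, add the numbers $(\xi_l^\alpha)^2$ one at a time to a running total, which is zero at the start of the stage. If the total first exceeds $u$ at $\alpha$, end the stage with $P^l$, replacing the block $\alpha$ by $\alpha\cup\{j\}$. For $\alpha=\emptyset$ this creates a new block.
\end{enumerate}
If all $d$ stages end without failure, the procedure \emph{succeeds} and outputs the last rectangle.

The probabilities of outputting $P$ by success or by failure are the same for all $x\in P$. Call them $s_P^S$ and $\phi_P^S$. Every step actually taken has $|\xi_l^\alpha|\le\sqrt\varepsilon\le\eta'$, so every output satisfies $\av gP\ge(1-\eta/2)\av gS$.

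In (3), the pair $(l,\alpha)$ is chosen with probability at most $(\xi_l^\alpha)^2/\varepsilon$, and at that moment all the $X_l^\alpha$ lie in $[\frac12,\frac32]$. By induction, the probability of holding $(P,\Pi)$ after stage $j$ is at most
\[
C\varepsilon^{-j}\prod_{\alpha\in\Pi}\big(\Delta_\alpha g(P)/\av gP\big)^2 .
\]
Failure requires one of the martingales to move by $\eta'$ with quadratic variation at most $\varepsilon$. Using Azuma's exponential inequality for this event, we obtain
\begin{equation}\label{procedure}
s_P^S\le C\varepsilon^{-d}\Gamma_g(P),\qquad
\sum_P\phi_P^S|P|\le Ce^{-c\eta^2/\varepsilon}|S| .
\end{equation}

By monotone convergence, we may assume that $E$ is covered by finitely many rectangles with $\av gR>\lambda$. Let $V(\eta)$ be the infimum of $\sum t_P\varrho(P)|P|$ over all $t_P\ge0$, supported on the $P\in\mathcal G$ with $\av gP\ge(1-\eta)\lambda$, such that $\sum t_P\ind_P\ge1$ almost everywhere on $E$. Then $w(E)\le V(\frac12)$ and $V(\eta)\le V(0)<\infty$.

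Given a competitor $(t_S)$ for $V(\eta/2)$, run the procedure in each $S$. On the rectangles allowed for $V(\eta)$, set
\[
t_P'=C\varepsilon^{-d}\Gamma_g(P)+\sum_St_S\phi_P^S .
\]
Suppose that the first terms add up to $\tau<1$ at $x\in E$. Then each $S\ni x$ fails at $x$ with probability at least $1-\tau$. So $(t_P')$ is a competitor for $V(\eta)$, and \eqref{procedure} gives
\[
V(\eta)\le C\varepsilon^{-d}\Sigma+CTe^{-c\eta^2/\varepsilon}V(\eta/2).
\]
Taking $\varepsilon$ to be a small multiple of $\eta^2/\log(eT)$, we get
\[
V(\eta)\le C\eta^{-2d}\log^d(eT)\Sigma+2^{-2d-1}V(\eta/2).
\]
Iterating from $\eta=\frac12$ proves the theorem.
\end{proof}

The first application is a nearly linear bound in the weighted Tauberian condition, which is studied in \cite{HLP}.

\begin{corollary}\label{tauber}
If $E$ is a union of rectangles, then
\[
w\big(\{M\ind_E>\tfrac12\}\big)\lesssim AL^Cw(E).
\]
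\end{corollary}

\begin{proof}
Let $F_k=E\cap\{2^k\le w<2^{k+1}\}$. On three quarters of any rectangle $R$ we have
\[
8^{1-p}A^{-1}\av wR\le w\le8\av wR ,
\]
by Chebyshev's inequality for $w$ and $w^{1-p'}$. Hence $\{M\ind_E>\frac12\}\subseteq\bigcup_k\{M\ind_{F_k}>\lambda\}$ with $\lambda=c/L$.

Put $g=\ind_{F_k}$. If $\av gP\ge\lambda/2$, the $A_p$ condition gives $\av wP\lesssim A\lambda^{1-p}2^k$. So Theorem \ref{covering} applies with constant $\varrho$, and it suffices to prove
\[
\sum_{\av gP\ge\lambda/2}|P|\,\Gamma_g(P)\lesssim\lambda^{-2d}|F_k| .
\]
Products of leaves contribute at most $|F_k|$. Fix a nonempty set of active directions and a partition $\Pi$ of it into $s$ blocks. For $\alpha\in\Pi$, let $g_{\alpha,l}$, $l\in\mathbb N^\alpha$, be the martingale differences of $g$ in the variables $\alpha$. On $P$ we have $|\Delta_\alpha g(P)|\le Mg_{\alpha,l}$, where $l$ is the scale of $P_\alpha$. The H\"older, Fefferman--Stein and Littlewood--Paley inequalities give
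\[
\sum_P|P|\prod_{\alpha\in\Pi}\Delta_\alpha g(P)^2
\le\int\prod_{\alpha\in\Pi}\sum_l(Mg_{\alpha,l})^2
\lesssim\|g\|_{2s}^{2s}=|F_k| .\qedhere
\]
\end{proof}

\begin{corollary}\label{crude}
For $1<q<\infty$ and $f\ge0$,
\[
\int\sup_R\Big(\av\sigma R^p\big(\sav fR\big)^q\ind_R\Big)w\lesssim A^2QL^C\int f^q\sigma .
\]
\end{corollary}

\begin{proof}
It suffices to treat finitely many rectangles. List them in decreasing order of $\Phi_R=\av\sigma R^p(\sav fR)^q$. As in \cite{CF}, select a rectangle if at most half of it is covered by those selected before it. The uncovered parts of the selected rectangles $S$ form a sparse system with $a_S\ge\frac12$.

Let $E_t$ be the union of the selected $S$ with $\Phi_S>t$. Every $R$ with $\Phi_R>t$ lies in $\{M\ind_{E_t}>\frac12\}$. Applying Corollary \ref{tauber} and integrating in $t$, we bound the left side by a constant times
\[
AL^C\sum_S\Phi_Sw(S)\le A^2L^C\sum_S\sigma(S)\big(\sav fS\big)^q .
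\]
Theorem \ref{embedding} completes the proof.
\end{proof}

Theorem \ref{alld} is the case $q=p$, since $(A^2Q)^{1/p}=A^{\frac1p+\frac1{p-1}}$.

\section{The estimate in three dimensions}\label{sec3}

To remove the extra factor $A$, we apply Theorem \ref{covering} directly to $\nu=f\sigma$. This requires a bound for sums of $\Gamma_\nu$. We begin with a lemma in one variable, which says that a family of positive martingales has essentially one common clock.

Let $J_i\subseteq[0,1)$ be dyadic intervals of generations $l_i$, finitely many in each generation, and let $b_i>0$. On $J_i$ let $(v_l^i)_{l\ge l_i}$ be a positive dyadic martingale with increments $\pm\beta_l^iv_l^i$. Sums at time $l$ and at a point $x$ run over those $i$ with $x\in J_i$ and $l_i\le l$. Put
\[
h=\sum_ib_i\ind_{J_i},\qquad
B=\sum_ib_iv_{l_i}^i\ind_{J_i},\qquad
F=\sum_{i,l}b_iv_l^i(\beta_l^i)^2 .
\]

\begin{lemma}\label{clock}
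Suppose that $v_l^i\le H$ on $J_i$ for all $i,l$. There are functions $\omega_l\ge0$ with $\sum_l\omega_l\le1$ such that, for all $K\ge1$,
\[
\int\sum_{i,l}b_iv_l^i(\beta_l^i)^2\,\ind\{(\beta_l^i)^2>K\omega_l\}
\lesssim\frac1K\int F+\int H+\int B\,\ell(h).
\]
\end{lemma}

\begin{proof}
For each $i$, add a second martingale with the same $J_i$, $b_i$ and initial value, which stays constant. In the enlarged family put
\[
V_l=\sum_ib_iv_l^i,\qquad
\bar\beta_l=V_l^{-1}\sum_ib_iv_l^i\beta_l^i,\qquad
\Phi_l=\sum_ib_iv_l^i\log(v_l^i/V_l).
\]
These are zero when the sums are empty. Let $V_l^-$ and $\Phi_l^-$ be the same quantities computed without the martingales that start at time $l$. Let $B_l$ be the part of $B$ with $l_i\le l$. Then
\[
B_l\le V_l\le2hH,\qquad V_l-V_l^-=2(B_l-B_{l-1}).
\]
Write $\E_l$ for the dyadic conditional expectation. The next two estimates are proved up to a finite time, and follow in general by monotone convergence.

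First, $\Phi_l\le V_l\log(H/V_l)\le H$. Pinsker's inequality for two-point distributions gives
\[
\E_l\Phi_{l+1}^--\Phi_l\ge\frac12\sum_ib_iv_l^i(\beta_l^i-\bar\beta_l)^2 .
\]
When new martingales enter,
\[
\Phi_l^--\Phi_l\le V_l-V_l^-+\sum_{i:\,l_i=l}b_iv_l^i\log(V_l/v_l^i).
\]
Since $v\log(V/v)\le2v\ell(h)+V(e+h)^{-2}$, the sum of the right sides over $l$ is $O(B\ell(h)+H)$. Telescoping gives
\begin{equation}\label{variance}
\int\sum_{i,l}b_iv_l^i(\beta_l^i-\bar\beta_l)^2\lesssim\int H+\int B\,\ell(h).
\end{equation}

Second, let $G=\sum_l\sqrt{V_l}\,\bar\beta_l^2$. We have
\[
\E_l\sqrt{V_{l+1}^-}\le\sqrt{V_l}\,(1-\bar\beta_l^2/8),\qquad
\sqrt{V_l}-\sqrt{V_l^-}\le4\big(\sqrt{B_l}-\sqrt{B_{l-1}}\big).
\]
Therefore
\[
\E_l\sum_{k\ge l}\sqrt{V_k}\,\bar\beta_k^2\lesssim\sqrt{V_l}+\E_l\sqrt B .
\]
Expanding the square, and using $\sum_lV_l\bar\beta_l^2\le F$, we get $\int G^2\lesssim\int F+\int G\sqrt B$. Hence
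\begin{equation}\label{Gbound}
\int G^2\lesssim\int F+\int B .
\end{equation}

Take $\omega_l=\sqrt{V_l}\,\bar\beta_l^2/G$, or $0$ if $G=0$. Terms with $|\beta_l^i|>2|\bar\beta_l|$ are controlled by \eqref{variance}. For the other terms, $(\beta_l^i)^2>K\omega_l$ forces $\sqrt{V_l}<4G/K$. Their sum is then at most $16G^2/K$, and \eqref{Gbound} applies.
\end{proof}

Next we make all martingale steps small, by a random walk device of the kind used in \cite{KT}. Start with functions that are constant on the cubes of side $2^{-n}$, and fix a large integer $m$. Read the binary digits of $x\in[0,1)$ as the steps of a simple random walk. Run it from $0$ until it reaches $\pm m$, record the sign, and do this $n$ times. The $n$ signs select an interval of length $2^{-n}$, uniformly at random. The new leaves are the maximal dyadic intervals on which all $n$ walks are complete. Composing our functions with this selection in each variable gives their \emph{$m$-refinement}.

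Refinement preserves joint distributions. Every old average is also a new average, so $\int M(f\sigma)^pw$ does not decrease. Every new average is a convex combination of averages over at most $2^d$ children of one old rectangle. Thus \eqref{standing} persists with $2^{dp}A$ in place of $A$.

Call $P$ \emph{interior} if all its directions are active. For every refined function $g$ and every union $U$ of rectangles,
\begin{equation}\label{small}
|\Delta_\alpha g(P)|\le m^{-|\alpha|}\|g\|_\infty,\qquad
\sum_{P\subseteq U,\ P\text{ interior}}|P|\le(4nm^2)^d|U| .
\end{equation}
The first bound holds because a step changes the probability of either sign by $1/(2m)$. For the second, the expected remaining number of steps is always at most $nm^2$, so we can apply Carleson's embedding theorem to $\ind_U$ in each variable.

The following theorem is a multiparameter relative of the summation conditions for $A_\infty$ weights in \cite{FKP}.

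\begin{theorem}\label{count}
Let $d\le3$ and $0<\kappa<1$. Let $0<\nu\le\sigma$ be step functions, pass to their $m$-refinements, and put $Z_P=\sigma(P)/\nu(P)\ge1$. If $m$ is large enough, then for every union $U$ of rectangles,
\[
\sum_{P\subseteq U}\nu(P)Z_P^{-\kappa}\,\Gamma_\nu(P)\lesssim QL^C\nu(U).
\]
\end{theorem}

\begin{proof}
We use induction on $d$, for all $\kappa$; the case $d=0$ is trivial. Write $\Lambda$ for quantities of the form $QL^C$. Rectangles whose $j$th side is a leaf are handled by applying the induction hypothesis on the slices with $x_j$ fixed. Their total contribution is $O(\Lambda\nu(U))$. It remains to treat interior rectangles, and $\sum^*$ denotes a sum over the interior $P\subseteq U$.

Constants in the error terms $O(m^{-2d-1})$ below may depend on $\nu$ and $\sigma$. By \eqref{small}, for large $m$ such errors contribute at most $\nu(U)$ to $\sum^*\nu(P)(\cdots)$, uniformly in $U$.

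\smallskip\noindent\emph{Step 1: second order identities.}
Put
\[
\beta_\alpha=\frac{\Delta_\alpha\nu(P)}{\av\nu P},\qquad
c_{\alpha,j}=\beta_{\alpha\cup\{j\}}-\beta_\alpha\beta_j\quad(j\notin\alpha).
\]
Fix $j$ and let $\hat\jmath$ be the set of the other directions. A \emph{row} consists of the rectangles with the same $P_{\hat\jmath}$. Move along a row by choosing a half of $P_j$ with probability proportional to its $\nu$-measure. Write $\E^\nu$ for the expectation over one such step, and $\partial$ for the increment.

The half with sign $r$ has probability $(1+r\beta_j)/2$. So $\xi=r/(1+r\beta_j)$ has mean $0$ and variance $1+O(m^{-2})$. Direct computation gives
\[
\partial\beta_\alpha=c_{\alpha,j}\xi,\qquad
\partial Z=Z\zeta\xi,\qquad
\zeta=\Delta_j\sigma(P)/\av\sigma P-\beta_j .
\]
Let $Y$ be either $\beta_{\hat\jmath}$ or $\prod_{i\ne j}\beta_i$; these agree if $d\le2$. In both cases
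\[
\partial Y=(u_1+u_2)\xi+s\xi^2,\qquad Ys=u_1u_2 .
\]
For $Y=\beta_{\hat\jmath}$ we have $u_1=c_{\hat\jmath,j}$ and $u_2=s=0$. For $d=3$, $j=3$ and $Y=\beta_1\beta_2$ we have
\[
u_1=c_{1,3}\beta_2,\qquad u_2=c_{2,3}\beta_1,\qquad s=c_{1,3}c_{2,3},
\]
and similarly for the other $j$. By \eqref{small} and Taylor's formula, up to $O(m^{-2d-1})$,
\[
\E^\nu\partial(Y^2Z^{-\kappa})=Z^{-\kappa}\Big[(u_1+u_2)^2-2\kappa(u_1+u_2)Y\zeta
+\tfrac{\kappa(\kappa+1)}2Y^2\zeta^2+2u_1u_2\Big].
\]
Since $0<\kappa<1$, the first three terms form a positive definite form in $(u_1+u_2,Y\zeta)$.

The sum $\sum^*\nu(P)\E^\nu\partial(Y^2Z^{-\kappa})$ telescopes along the rows. It is at most the sum of $\nu(P)Y^2Z^{-\kappa}$ over the rectangles of these rows whose $j$th side is a leaf. There $Y^2\le\Gamma_\nu$, so this is $O(\Lambda\nu(U))$. For $Y=\beta_{\hat\jmath}$ we conclude that
\begin{equation}\label{ito}
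{\sum}^*\nu(P)Z^{-\kappa}\big(u_1^2+u_2^2+Y^2\zeta^2\big)\lesssim\Lambda\nu(U).
\end{equation}
For $Y=\beta_1\beta_2$ we use $2u_1u_2\ge-\frac12(u_1-u_2)^2$ and the identity
\begin{equation}\label{three}
u_1-u_2=\beta_{13}\beta_2-\beta_{23}\beta_1=c_{23,1}-c_{13,2}.
\end{equation}
Both terms on the right are controlled by the case of \eqref{ito} already proved, in directions $1$ and $2$. Thus \eqref{ito} holds for both choices of $Y$. This is the step that requires $d\le3$.

For $d=2$ we have $\beta_{12}=c_{1,2}+\beta_1\beta_2$. For $d=3$ we have
\[
\beta_{13}\beta_2=c_{1,3}\beta_2+\beta_1\beta_2\beta_3,\qquad
\beta_{123}=c_{13,2}+\beta_{13}\beta_2 .
\]
By \eqref{ito} and symmetry, we may therefore replace $\Gamma_\nu$ by $\prod_j\beta_j^2$.

Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\delta\le1$, put
\[
\mathcal T={\sum}^*\nu(P)\chi(\delta Z_P)^2\prod_j\beta_j^2 ,
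\]
which is finite by \eqref{small}. We will prove
\begin{equation}\label{goal}
\mathcal T\lesssim\delta^{-\kappa}\log(e/\delta)\Lambda\nu(U).
\end{equation}
To deduce the theorem, apply \eqref{goal} with $\kappa/2$, multiply by $\delta^\kappa$, and sum over dyadic $\delta$.

\smallskip\noindent\emph{Step 2: cutting the rows.}
Fix $j$, and let $Y=\prod_{i\ne j}\beta_i$ and $z=\chi(\delta Z)Y$. Taylor's formula gives, uniformly in $\delta$,
\[
\E^\nu(\partial z)^2+|z|\,|\E^\nu\partial z|
\lesssim\ind_{\{\delta Z\le2\}}\big(u_1^2+u_2^2+Y^2\zeta^2\big)+O(m^{-2d-1}).
\]
In each row, start at the maximal rectangles contained in $U$. Descend until $z$ differs from its starting value $z_0$ by more than $|z_0|/2$, then start again, and continue down to the leaves. This cuts the interior rectangles in $U$ into \emph{pieces}. Discard those with $z_0=0$, on which $z$ vanishes. Let $P^i$ be the top rectangle of piece $i$, and put $b_i=z(P^i)^2$. On that piece, $b_i/4\le z^2\le4b_i$.

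We claim that for every union of rectangles $U'\subseteq U$,
\begin{equation}\label{pieces}
\sum_{i:\,P^i\subseteq U'}b_i\nu(P^i)\lesssim\delta^{-\kappa}\Lambda\nu(U').
\end{equation}
Let $z_*$ be the value on leaving a piece. Either $z_0^2\le4(z_*-z_0)^2$, or the exit is at a leaf and $z_0^2\le4z_*^2$. The exits of the second kind are controlled by the induction hypothesis. The expectation of $(z_*-z_0)^2$ is the expected sum, over the piece, of
\[
\E^\nu(\partial z)^2+2(z-z_0)\E^\nu\partial z .
\]
Here $|z-z_0|\le|z|$. The pieces are disjoint, so \eqref{ito} for $U'$ gives \eqref{pieces}.

Put $h_j=\sum_ib_i\ind_{P^i}$ and $B_j=\sum_ib_i\av\nu{P^i}\ind_{P^i}$. Since $Z_{P^i}\le2/\delta$, \eqref{pieces} gives $\int h_j\sigma\lesssim\delta^{-2}\Lambda\nu(U)$. Let $U_t$ be the union of the $P^i$ with $\av{h_j^{1/p'}}{P^i}>t$. The bound \eqref{iteration} for $M$ on $L^{p'}(\sigma)$ shows that
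\[
\nu(U_t)\le\sigma(U_t)\lesssim(eA/\delta)^Ct^{-p'}\nu(U).
\]
By Jensen's inequality, $\av{\ell(h_j)}{P^i}\lesssim\ell\big(\av{h_j^{1/p'}}{P^i}\big)$. Apply \eqref{pieces} to $U$, and to $U_t$ for dyadic $t\ge(eA/\delta)^C$. This gives
\begin{equation}\label{inflow}
\int B_j\,\ell(h_j)\lesssim\delta^{-\kappa}\log(e/\delta)\Lambda\nu(U).
\end{equation}

\smallskip\noindent\emph{Step 3: comparison with a sparse system.}
Define
\[
H(x)=2\sup\{\av\nu P:\ x\in P\subseteq U,\ Z_P\le2/\delta\}.
\]
Linearize the supremum over a finite family by disjoint sets $E_P\subseteq P$, and let $a_P=|E_P|/|P|$. With $f=\nu/\sigma\le1$, Theorem \ref{embedding} gives
\[
\sum_P|E_P|\av\nu P\le(2/\delta)^\kappa\sum_Pa_P\sigma(P)\big(\sav{f\ind_U}P\big)^{1+\kappa}
\lesssim\delta^{-\kappa}\Lambda\nu(U).
\]
Hence
\begin{equation}\label{Hbound}
\int H\lesssim\delta^{-\kappa}\Lambda\nu(U).
\end{equation}

Fix $j$ and $x_{\hat\jmath}$. Each piece $i$ with $x_{\hat\jmath}\in P^i_{\hat\jmath}$ defines a Lebesgue martingale in $x_j$: take $\av\nu P$ along the row, starting at $P^i$ and stopping on leaving the piece. Its relative increments on the piece are $\pm\beta_j$. It is bounded by $H$, since passing to a half at most doubles an average. Apply Lemma \ref{clock} with the weights $b_i$, and call the resulting functions $\omega_l^j(x)$.

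Let $l_j$ denote the generation of $P_j$, and write
\[
\mathcal T=\int{\sum}^*\av\nu P\,\chi(\delta Z_P)^2\prod_j\beta_j^2\,\ind_P(x)\,dx .
\]
By Lemma \ref{clock}, the pairs $(P,x)$ with $\beta_j^2>K\omega_{l_j}^j(x)$ contribute at most a constant times
\[
\frac{\mathcal T}K+\int H+\int B_j\,\ell(h_j).
\]
The pairs that satisfy $\beta_j^2\le K\omega_{l_j}^j(x)$ for every $j$ contribute at most
\[
K^d\int H\prod_j\sum_l\omega_l^j\le K^d\int H .
\]
Choose $K$ to be a large constant and absorb the terms $\mathcal T/K$. Then \eqref{inflow} and \eqref{Hbound} give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q=(1+p)/2$ and $\delta=(2A)^{-1/(p-q)}$, so that $\log(1/\delta)\approx L$. We first show that, for step functions $0\le f\le1$,
\begin{equation}\label{restricted}
\int M(f\sigma)^pw\lesssim AQL^C\int f\sigma .
\end{equation}
By continuity we may assume $f>0$. Put $\nu=f\sigma$ and pass to an $m$-refinement with $m$ large. Let
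\[
\Psi(x)=\sup\{\av\nu P:\ x\in P,\ \sav fP<\delta\}.
\]
Then $\Psi^p\le\delta^{p-q}\sup_P\av\sigma P^p(\sav fP)^q\ind_P$. By Corollary \ref{crude}, $\int\Psi^pw$ satisfies the bound in \eqref{restricted}.

Apply Theorem \ref{covering} to $\nu$ and $E_\lambda=\{M\nu>\lambda,\ \Psi<\lambda/2\}$, with $\varrho(P)=CA\av\sigma P^{1-p}$. Every $S\in\mathcal G$ has $\av\nu S\ge\delta\av\sigma S$. So $\av\nu P\ge\av\nu S/2$ implies $\av\sigma P\ge\delta\av\sigma S/2$, and we may take $T=(2/\delta)^{p-1}$. Integrating in $\lambda$, we get
\[
\int_0^\infty\lambda^{p-1}w(E_\lambda)\,d\lambda
\lesssim AL^d\sum_P\nu(P)Z_P^{1-p}\,\Gamma_\nu(P).
\]
Theorem \ref{count} with $\kappa=\min(p-1,\frac12)$ now proves \eqref{restricted}.

For a general step function $f\ge0$, put $f_k=f\ind_{\{2^k<f\le2^{k+1}\}}$. Fix $R$ with $t=\sav fR>0$. If the set $\{f>t/\delta\}$ contributes at least $t/4$ to this average, then
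\[
t^p\lesssim\delta^{p-q}\big(\sav{f^{p/q}}R\big)^q .
\]
Otherwise the set $\{t/4<f\le t/\delta\}$ contributes at least $t/2$, and some $k$ has $\sav{f_k}R\gtrsim t/L$. Consequently
\[
M(f\sigma)^p\lesssim L^p\sum_kM(f_k\sigma)^p
+A^{-1}\sup_R\av\sigma R^p\big(\sav{f^{p/q}}R\big)^q\ind_R .
\]
Apply \eqref{restricted} to each $2^{-k-1}f_k$, and Corollary \ref{crude} to the last term. We obtain
\[
\int M(f\sigma)^pw\lesssim AQL^C\int f^p\sigma .
\]
Since $(AQ)^{1/p}=A^{1/(p-1)}$, the theorem follows.
\end{proof}

\section*{AI usage}
This paper, including its proofs, was produced by a language model.

\end{document}
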